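\documentclass[11pt,reqno]{amsproc}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\def\T{{\mathbb T}^2}
\def\E{{\mathbb E}}
\def\P{{\mathbb P}}
\def\R{{\mathbb R}}
\def\X{{\mathcal X}}
\def\ZZ{{\mathcal Z}}
\def\curl{\mathop{\rm curl}\nolimits}
\def\ddiv{\mathop{\rm div}\nolimits}
\newcommand\wn[1]{[\![#1]\!]}

\title[Loss of analyticity for second-grade fluids]{Loss of analyticity and determining modes for the randomly forced second-grade fluid equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the two-dimensional second-grade fluid equations driven by a smooth force and by an arbitrarily weak white noise, which may act on only four Fourier modes. For all values of the viscosity and of the material parameter we prove that, almost surely, the radius of analyticity of every solution tends to zero exponentially fast, and that no stationary solution is smooth. We also prove that finitely many modes determine the long-time behavior, with no smallness assumption. Both results rest on a proof of Lagrangian chaos for this non-smoothing system.
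\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the long-time regularity of a forced fluid whose equations are dissipative but have no smoothing effect. We study the second-grade fluid equations
\begin{equation}\label{eq:u}
\partial_t(u-\alpha^2\Delta u)-\nu\Delta u+\curl(u-\alpha^2\Delta u)\times u+\nabla p=f,\qquad \ddiv u=0,
\end{equation}
for mean-free velocities on $\T=\R^2/2\pi\mathbb Z^2$. Here $\nu>0$ is the viscosity and $\alpha>0$ is a material parameter.

The model goes back to Dunn and Fosdick \cite{DF}. In two dimensions it is globally well posed in $H^3$ \cite{CO} and has a compact global attractor \cite{MRW}. Paicu, Raugel, and Rekalo \cite{PRR} showed that for a smooth force the attractor lies in $H^m$ if $\alpha$ is small enough, depending on $m$. For small $\alpha$ they also obtained a finite number of determining modes. Paicu and Vicol \cite{PV} proved that when $f=0$ the radius of analyticity of a solution stays above a positive constant for all time.

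These works leave two questions about the forced dynamics. The first is whether the radius of analyticity stays bounded below under analytic forcing, as it does for the Navier--Stokes equations with deterministic \cite{FT} or random \cite{Ma} forces. The second is whether the finite-dimensional behavior survives when $\alpha$ is not small. We answer both for randomly perturbed forces. The first answer is negative for every $\alpha>0$, and the second is positive.

We use the vorticity $\omega=\curl(u-\alpha^2\Delta u)$ and the notation
\[
\gamma=\nu/\alpha^2,\qquad G=(I-\alpha^2\Delta)^{-1},\qquad K=\nabla^\perp\Delta^{-1}G .
\]
Taking $\curl f=g+\sigma\dot W$ turns \eqref{eq:u} into
\begin{equation}\label{eq:w}
d\omega+\bigl(u\cdot\nabla\omega+\gamma(I-G)\omega\bigr)dt=g\,dt+\sigma\,dW,\qquad u=K\omega .
\end{equation}
The function $g\in C^\infty(\T)$ is mean-free and otherwise arbitrary. The noise is $\sigma W=\sum_{k\in\ZZ}b_kW^ke_k$, where $\ZZ=-\ZZ$ is a finite subset of $\mathbb Z^2\setminus\{0\}$ and the $W^k$ are independent Brownian motions. For each pair $\pm k$, one of $e_{\pm k}$ is $\cos(k\cdot x)$ and the other is $\sin(k\cdot x)$. The amplitudes $b_k\neq0$ may be arbitrarily small. Throughout we assume the condition of Hairer and Mattingly \cite{HM}:
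\begin{equation}\label{eq:H}
\ZZ\text{ generates }\mathbb Z^2\text{ and contains two vectors of different lengths.}
\end{equation}
An example is $\ZZ=\{\pm(1,0),\pm(1,1)\}$. Our main results are the following.

\begin{theorem}\label{thm:loss}\emph{(Loss of analyticity)}
Fix $\nu,\alpha>0$. There is $\lambda>0$ such that for every integer $m>\gamma/\lambda$ and every $\omega_0\in C^m(\T)$, almost surely
\begin{equation}\label{eq:growth}
\liminf_{t\to\infty}\frac1t\log\|\omega(t)\|_{C^m}\ge m\lambda-\gamma>0 .
\end{equation}
Consequently:
\begin{enumerate}
\item If $\omega_0$ is smooth, the following holds almost surely. Whenever $|\partial^\beta\omega(t,x)|\le Ce^{Ct}\beta!^s/\tau(t)^{|\beta|}$ for some $C,s\ge 1$ and all $\beta,t,x$, the radius $\tau$ satisfies $\limsup_{t\to\infty}t^{-1}\log\tau(t)\le-\lambda$.
\item Invariant probability measures for \eqref{eq:w} on $L^2$ exist, and each of them gives mass zero to $C^m(\T)$.
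\end{enumerate}
\end{theorem}

Some condition such as \eqref{eq:H} is necessary. If $g=0$ and all forced modes have the same length, the solution starting from rest is a trigonometric polynomial of fixed degree for all time.

\begin{theorem}\label{thm:modes}\emph{(Determining modes)}
Fix $\nu,\alpha>0$. There is $M_*$ with the following property. Let $\omega,\tilde\omega$ solve \eqref{eq:w} with the same noise and with initial data in $H^1$. If the Fourier coefficients of $\omega(t)-\tilde\omega(t)$ with $|k|\le M_*$ tend to zero in probability as $t\to\infty$, then $\|u(t)-\tilde u(t)\|_{H^3}\to0$ in probability.
\end{theorem}

Both theorems follow from estimates on the flow map $X_t$ of $u$.

\begin{theorem}\label{thm:lag}\emph{(Lagrangian chaos)}
Fix $\nu,\alpha>0$. There are $\lambda,a,C>0$ such that for all $\omega_0\in H^1$, $x\in\T$, unit vectors $e$, and $t\geq0$,
\[
\E|DX_t(x)e|^{-2}\le C(1+t)e^{a\|\omega_0\|_{H^1}},\qquad
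\E|DX_t(x)e|^{-1/8}\le Ce^{-\lambda t/8}e^{a\|\omega_0\|_{H^1}} .
\]
\end{theorem}

Physicists have predicted that the vorticity of a linearly damped fluid has only finite regularity, set by the ratio of the damping rate to the Lagrangian stretching rate \cite{Be,NOAG}. That prediction treats the vorticity as a passive scalar. Theorem~\ref{thm:loss} proves this obstruction to smoothness for the actual, active vorticity of \eqref{eq:u}. Lagrangian chaos for the stochastic Navier--Stokes equations is due to Bedrossian, Blumenthal, and Punshon-Smith \cite{BBP}, and for degenerate forcing to Cooperman and Rowan \cite{CR}; both proofs use parabolic smoothing. Stochastic second-grade fluids were studied in \cite{RS,WZZ}. For the randomly forced damped Euler equations, the recent mixing theorem of \cite{BFZ} requires large damping. We know of no earlier result like the three above for a transport equation with arbitrarily weak damping and no diffusion.

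The main difficulty is a circularity. The vorticity is rough, so its perturbations must be measured in a norm close to $H^{-1}$. Transport can amplify this norm faster than $e^{\gamma t}$ by unmixing fine filaments, and the amplification of its square is $Z_t=|DX_te|^{-2}$. To control perturbations we therefore need a bound on $\E Z_t$. But to bound $\E Z_t$ we must vary the noise and control the resulting perturbation.

The new observation is that this loop gains a square root. The quantity $Z_t$ is the derivative of an angle, so an integration by parts on Wiener space bounds $\E Z_t$ by the \emph{first} power of the size of a perturbation. Thus $\E Z_t\lesssim e^{\mu t}$ improves itself to $\E Z_t\lesssim e^{\mu t/2}$, and we iterate.

Several tools are borrowed. The approximate integration by parts is that of \cite{HM}, and the quadratic variation argument is that of \cite{MP}. The special role of the moment of order $-2$ is classical for stochastic flows \cite{BS}. The link between negative Sobolev norms and moments of $DX_t$ is used for passive scalars in \cite{BFP}.

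We do not treat purely deterministic forces, and we do not claim that the threshold $\gamma/\lambda$ is sharp. The method uses that $K$ gains three derivatives, and it does not cover the damped Euler equations.

\section{Preliminaries}

All vorticities are mean-free. We write $\Lambda=(-\Delta)^{1/2}$ and $\|\rho\|_{-j,p}=\|\Lambda^{-j}\rho\|_{L^p}$, and we normalize Fourier coefficients so that $\|\rho\|_{L^2}^2=\sum|\hat\rho_k|^2$. Constants may depend on $\nu,\alpha,g,\sigma$. For $2<p\le4$ and $0<\delta<1-2/p$, the Sobolev embedding gives
\begin{equation}\label{eq:K}
\|K\rho\|_{C^2}\le C_p\|\rho\|_{L^p},\qquad
\|K\rho\|_{C^1}\le C_{p,\delta}\|\rho\|_{-1,p}^{1-\delta}\|\rho\|_{-2,p}^{\delta}.
\end{equation}
Let $S_M$ be a smooth Fourier cutoff supported in $|k|\le 2M$ and equal to one for $|k|\le M$, and let $\Pi_M=I-S_M$. These operators are bounded on $L^p$ uniformly in $M$, and $\|\Pi_M\rho\|_{-2,p}\le CM^{-1}\|\rho\|_{-1,p}$.

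\subsection{Vorticity formulation}
Equation \eqref{eq:w} is solved path by path, since $\bar\omega=\omega-\sigma W$ satisfies the transport equation
\begin{equation}\label{eq:bar}
(\partial_t+u\cdot\nabla+\gamma)\bar\omega=\gamma G\omega+g-\gamma\sigma W-u\cdot\nabla\sigma W .
\end{equation}
We use the following standard facts (cf.~\cite{CO,RS}), which follow from an $H^{-1}$ estimate for differences and the method of characteristics. For $2\le p\le4$ there is a unique solution in $C([0,T];L^p)$, and it depends continuously on $(\omega_0,W)\in L^p\times C([0,T])$. Regularity of class $C^m$ is propagated. For smooth $\omega_0$ the solution is continuously differentiable in $W$ along Cameron--Martin directions.

Put $B(\rho,\omega)=K\rho\cdot\nabla\omega$ and $a_k=|k|^2(1+\alpha^2|k|^2)$. Then
\[
B(e^{ik\cdot x},e^{il\cdot x})+B(e^{il\cdot x},e^{ik\cdot x})=(k^\perp\cdot l)(a_k^{-1}-a_l^{-1})e^{i(k+l)\cdot x}.
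\]
By \cite[Section 4]{HM}, under \eqref{eq:H} every nonzero lattice point is reached from $\ZZ$ by steps $l\mapsto k+l$ with $k\in\ZZ$, $k^\perp\cdot l\ne0$, and $|k|\ne|l|$. This gives the following saturation property.

\smallskip\noindent
(S) \emph{Let $\mathcal V$ be a linear space containing $e_k$ for $k\in\ZZ$. Suppose that $B(e,e_k)+B(e_k,e)\in\mathcal V$ for every $k\in\ZZ$ and every real Fourier mode $e\in\mathcal V$. Then $\mathcal V$ contains all mean-free trigonometric polynomials.}

\subsection{A Lyapunov function}
For a large constant $A$ define
\[
n(\omega)=(1+\|\omega\|_{L^4}^4)^{1/4},\quad q(\omega)=\sum_k\log(e|k|)\,|\hat\omega_k|^2,\quad N(\omega)=(q+An^3)^{1/3},
\]
and let $\mathcal E=\{N<\infty\}$. The sets $\{N\le R\}$ are compact in $L^p$ for $p<4$, and $N(\omega)\le C(1+\|\omega\|_{H^1})$. Fej\'er means do not increase $N$. By Fatou's lemma, it is therefore enough to prove the moment bounds below for smooth data.

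Given two solutions $\omega,\tilde\omega$ with the same noise, we write $N_t=\frac12(N(\omega_t)+N(\tilde\omega_t))$. When only one solution is mentioned, $\tilde\omega=\omega$.

\begin{lemma}\label{lem:lyap}
There are $A,c>0$ such that for all $a,b,t\ge0$,
\[
\E\exp\Bigl(a\int_0^tN_s\,ds+bN_t\Bigr)\le C_b\exp\bigl(C_at+(a/c+be^{-ct})N_0\bigr).
\]
\end{lemma}
The proof is in Section~\ref{app:lyap}. It is important that $C_a$ does not depend on $b$.

\subsection{Lagrangian variables and the linearized system}
Let $X_{s,t}$ be the flow of $u$ and let $U_{s,t}\rho=\rho\circ X_{s,t}^{-1}$. We omit $s$ when $s=0$. By \eqref{eq:K} and duality,
\begin{equation}\label{eq:U}
\|DX_{s,t}\|_{C^1}+\|U_{s,t}\|_{W^{-j,p}\to W^{-j,p}}\le Ce^{C\int_s^tN},\qquad j=1,2,
\end{equation}
uniformly for $2\le p\le4$.

Write $\mathbf e_\theta=(\cos\theta,\sin\theta)$, $x_t=X_t(x_0)$, and $DX_t(x_0)\mathbf e_{\theta_0}=e^{r_t}\mathbf e_{\theta_t}$, with $\theta_t\in\R$ continuous in $t$. Then $z_t=(x_t,\theta_t,r_t)$ solves $\dot z=F[u](z)$, where
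\[
F[u](z)=\bigl(u(x),\ \mathbf e_\theta^\perp\cdot\nabla u(x)\mathbf e_\theta,\ \mathbf e_\theta\cdot\nabla u(x)\mathbf e_\theta\bigr).
\]
Since $\ddiv u=0$, the $\theta$-derivative of the second entry is $-2$ times the third. Hence
\begin{equation}\label{eq:Z}
Z_t:=|DX_t(x_0)\mathbf e_{\theta_0}|^{-2}=e^{-2r_t}=\partial\theta_t/\partial\theta_0 .
\end{equation}

Fix $p\in(2,4)$ and let $\X=W^{-1,p}\times\R^4$, with norm $|(\rho,\zeta)|=\|\rho\|_{-1,p}+|\zeta|$. For $v=(\rho,\zeta)\in\X$ consider
\begin{equation}\label{eq:lin}
\begin{aligned}
\partial_t\rho+u\cdot\nabla\rho+\gamma(I-G)\rho+K\rho\cdot\nabla\tilde\omega&=\sigma h,\\
\dot\zeta-\partial_zF[u](z_t)\zeta-F[K\rho](z_t)&=0 .
\end{aligned}
\end{equation}
When $h=0$, the first equation is satisfied by $\omega-\tilde\omega$. When $\tilde\omega=\omega$, the system describes the variation of $(\omega_t,z_t)$ caused by a variation $v_0$ of the data and a variation $\int_0^th$ of $W$.

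We write the solution as $v_t=J_tv_0+\mathcal A_th$, and denote the homogeneous propagator by $J_{s,t}$. We have $\|K\rho\cdot\nabla\tilde\omega\|_{-1,p}\le C\|K\rho\|_{L^\infty}\|\tilde\omega\|_{L^p}$. Thus \eqref{eq:K}, \eqref{eq:U}, and Duhamel's formula give
\begin{equation}\label{eq:J}
\|J_{s,t}\|_{\X\to\X}\le C_pe^{C_p\int_s^tN}.
\end{equation}

\section{The Lagrangian flow}

For $\mu\ge0$ we say that $(P_\mu)$ holds if there are $C,a$ such that
\[
\E Z_t\le Ce^{\mu t+aN(\omega_0)}\qquad\text{for all }t\ge0,\ \omega_0\in\mathcal E,\ x_0,\ \theta_0 .
\]
By \eqref{eq:U} and Lemma~\ref{lem:lyap}, $(P_\mu)$ holds for some $\mu$. We shall show that $\mu$ can be halved.

\subsection{High frequencies}
The first lemma says that $\E Z_T$ governs the mean-square effect of transport on high frequencies. It is proved in Section~\ref{app:sym}.

\begin{lemma}\label{lem:sym}
For all $T,R$ there is $C_{T,R}$ such that for $N(\omega_0)\le R$ and every deterministic $\rho$,
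\[
\E\|U_T\rho\|_{-1,2}^2\le\Bigl(1+8\sup_{x_0,\theta_0}\E Z_T\Bigr)\|\rho\|_{-1,2}^2+C_{T,R}\|\rho\|_{-2,2}^2 .
\]
\end{lemma}

\begin{proposition}\label{prop:high}
Assume $(P_\mu)$ and let $\kappa>\mu/2-\gamma$. There are $p\in(2,4)$ and $b,T,R,M>0$ with the following property. Write $\wn{Y}=(\E\, e^{bN_T}|Y|^p)^{1/p}$. Then for all $\omega_0,\tilde\omega_0\in\mathcal E$ and all $z_0$,
\begin{align}
\wn{J_Tv}&\le e^{\kappa T+bN_0/p}|v| &&\text{if }N_0>R,\label{eq:out}\\
\wn{J_T(\Pi_M\rho,0)}&\le\tfrac12e^{\kappa T+bN_0/p}\|\rho\|_{-1,p}&&\text{if }N_0\le R.\label{eq:in}
\end{align}
\end{proposition}

\begin{proof}
By \eqref{eq:U} and Lemma~\ref{lem:lyap} there is $L$, independent of $p\in[2,4]$, $b$, and $T$, such that
\begin{equation}\label{eq:crude}
\E\,e^{bN_T}\|U_T\rho\|_{-1,p}^p\le C_b\,e^{LT+(L+be^{-cT})N_0}\|\rho\|_{-1,p}^p .
\end{equation}
Suppose that $N_0\le R$ and that $M$ is large in terms of $T$ and $R$. Lemma~\ref{lem:sym} and $(P_\mu)$ give
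\[
\E\|U_T\Pi_M\rho\|_{-1,2}^2\le Ce^{\mu T+2aN_0}\|\rho\|_{-1,2}^2,
\]
with $C$ independent of $T,R,M$. Put $\epsilon=(p-2)/2$ and let $\Omega$ be the probability space. We apply the Riesz--Thorin theorem to $\Lambda^{-1}U_T\Pi_M\Lambda:L^p(\T)\to L^p(\Omega\times\T)$, using the last bound at $p=2$ and \eqref{eq:crude} with $b=0$ at $p=4$. This yields
\[
\E\|U_T\Pi_M\rho\|_{-1,p}^p\le Ce^{(\mu+\epsilon L)T+(2a+L)N_0}\|\rho\|_{-1,p}^p .
\]
The inequality $\E[e^{bN_T}Y]\le(\E Y)^{1-\epsilon}(\E[e^{bN_T/\epsilon}Y])^\epsilon$ and \eqref{eq:crude} then give
\begin{equation}\label{eq:main}
\E\,e^{bN_T}\|e^{-\gamma T}U_T\Pi_M\rho\|_{-1,p}^p\le C_{b,p}\,e^{(\mu+2\epsilon L-p\gamma)T+(2a+2L+be^{-cT})N_0}\|\rho\|_{-1,p}^p .
\end{equation}
Also, by \eqref{eq:J} and Lemma~\ref{lem:lyap}, for all $N_0$,
\begin{equation}\label{eq:crudeJ}
\wn{J_Tv}^p\le C_{b,p,T}\,e^{(L_p+be^{-cT})N_0}|v|^p .
\end{equation}

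We now fix the parameters in order. Choose $p$ so close to $2$ that $\mu+2\epsilon L-p\gamma<p\kappa$. Let $b=4(a+L+L_p)$. Choose $T$ so large that $e^{-cT}\le\frac12$ and the right side of \eqref{eq:main} is at most $4^{-p}e^{p\kappa T+bN_0}\|\rho\|^p_{-1,p}$. Then \eqref{eq:crudeJ} implies \eqref{eq:out} for $R$ large.

It remains to compare $J_t(\Pi_M\rho,0)$ with $(\rho^\flat_t,0)$, where $\rho^\flat_t=e^{-\gamma t}U_t\Pi_M\rho$. Their difference solves \eqref{eq:lin} with zero data and with source
\[
\bigl(\gamma G\rho^\flat-K\rho^\flat\cdot\nabla\tilde\omega,\ F[K\rho^\flat](z_t)\bigr).
\]
By \eqref{eq:K} and \eqref{eq:U}, this source has norm at most $CM^{-\delta}N_te^{C\int_0^tN}\|\rho\|_{-1,p}$. By \eqref{eq:J} and Lemma~\ref{lem:lyap}, the difference at time $T$ satisfies $\wn{\cdot}\le C_{T,R}M^{-\delta}\|\rho\|_{-1,p}$. Enlarging $M$ proves \eqref{eq:in}.
\end{proof}

\subsection{Low frequencies}
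In the rest of this section $\tilde\omega=\omega$. Let $\mathcal H=L^2(0,T;\R^{\ZZ})$. The next lemma is proved in Section~\ref{app:dense}.

\begin{lemma}\label{lem:dense}
For every $\omega_0\in\mathcal E$ and $z_0$, almost surely $\mathcal A_T:\mathcal H\to\X$ has dense range.
\end{lemma}

A \emph{cylindrical field} is a finite sum $h=\sum_j\varphi_jk_j$, where $k_j\in\mathcal H$ and each $\varphi_j$ is a $C_b^\infty$ function of finitely many Wiener integrals over $[0,T]$. Such fields are dense in $L^r(\Omega;\mathcal H)$ for $r<\infty$, where $\Omega$ carries the noise on $[0,T]$. The divergence $\delta(h)=\sum_j(\varphi_j\int k_j\,dW-D_{k_j}\varphi_j)$ has mean zero and finite moments. Gaussian integration by parts reads $\E D_hY=\E[Y\delta(h)]$; see \cite{Nu}.

\begin{proposition}\label{prop:control}
In the setting of Proposition~\ref{prop:high}, there are finitely many cylindrical fields $h_i$ and Borel functions $c_i(\omega_0,z_0,v)$, with $|c_i|\le C|v|$, such that $h=\sum c_ih_i$ satisfies
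\[
\wn{J_Tv+\mathcal A_Th}\le e^{\kappa T+bN_0/p}|v|\qquad\text{for all }\omega_0\in\mathcal E,\ z_0,\ v .
\]
\end{proposition}

\begin{proof}
If $N_0>R$, take $h=0$. Otherwise write $v=(\Pi_M\rho,0)+(S_M\rho,\zeta)$. The first part is handled by \eqref{eq:in}. The second lies in a fixed finite-dimensional space, and its coordinates in a basis $f_1,\dots,f_d$ are bounded by $C|v|$.

Fix $\epsilon>0$, a basis vector $f$, and a base point $(\omega_0,z_0)$. Take a dense sequence in $\mathcal H$ starting with $0$, and let $h^{j}$ minimize $|J_Tf+\mathcal A_Th|$ among its first $j$ terms. By Lemma~\ref{lem:dense} and dominated convergence, $\E|J_Tf+\mathcal A_Th^j|^{2p}\to0$. Since $\|\mathcal A_T\|$ has all moments, there is then a cylindrical field $h$ with
\begin{equation}\label{eq:cyl}
\E|J_Tf+\mathcal A_Th|^{2p}<\epsilon .
\end{equation}

The left side of \eqref{eq:cyl} is continuous in $(\omega_0,x_0,\theta_0)\in\{N\le R\}\times\T\times\R/2\pi\mathbb Z$, where the first factor has the $L^p$ topology. Indeed, along a convergent sequence of base points, $\omega$ converges in $C([0,T];L^p)$ and $u$ converges in $C([0,T];C^2)$. Hence $U_{s,t}$ converges strongly on $W^{-1,p}$, and the solution of \eqref{eq:lin} converges for each path. Uniform integrability follows from \eqref{eq:J}.

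The set of base points is compact, so finitely many fields suffice for \eqref{eq:cyl} at all base points and for all $f_i$. We combine them linearly. For small $\epsilon$, the Cauchy--Schwarz inequality shows that the second part of $v$, together with its control, contributes at most $\frac12e^{\kappa T}|v|$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:lag}}
We may assume that $\omega_0$ is smooth. Suppose that a variation $v_j\in\X$, measurable with respect to the noise up to time $jT$, is given. Let $h^{(j)}$ be the control on $[jT,(j+1)T]$ that Proposition~\ref{prop:control} assigns to $(\omega_{jT},z_{jT},v_j)$. For a fixed $w\in\X$ set
\[
v_{j+1}=J_{jT,(j+1)T}v_j+\int_{jT}^{(j+1)T}J_{s,(j+1)T}(\sigma h^{(j)}_s,0)\,ds+w .
\]
By the Markov property and Lemma~\ref{lem:lyap}, the numbers $s_j=(\E\,e^{bN_{jT}}|v_j|^p)^{1/p}$ satisfy
\begin{equation}\label{eq:s}
s_{j+1}\le e^{\kappa T}s_j+Ce^{bN_0/p}|w| .
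\end{equation}

Let $H$ be the concatenation of $h^{(0)},\dots,h^{(n-1)}$. Let $D_H$ denote the derivative with respect to $W$ in the direction $\int_0^\cdot H$, with $H$ held fixed. The coefficients $c_i$ on each interval depend only on the earlier noise. We may therefore integrate by parts one interval at a time, and the terms $\delta(h^{(j)})$ are martingale differences. Hence, with $\delta(H)=\sum_j\delta(h^{(j)})$,
\begin{equation}\label{eq:ibp}
\E D_HY=\E[Y\delta(H)],\qquad \E\,\delta(H)^2\le C\sum_{j<n}s_j^2 .
\end{equation}
We apply this to $\theta_{nT}$ and to functions of $r_{nT}$. These variables and their derivatives have all moments, by \eqref{eq:J}.

\smallskip
\emph{Step 1: halving the exponent.} Take $w=0$, and let $v_0$ be the unit vector in the $\theta$ direction. Then $v_n=J_{nT}v_0+D_H(\omega_{nT},z_{nT})$. By \eqref{eq:Z}, the $\theta$ component of this identity is
\[
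v_n^\theta=Z_{nT}+D_H\theta_{nT}.
\]
Since $|\dot\theta_t|\le CN_t$, we have $\E|\theta_{nT}-\theta_0|^2\le Cn^2N_0^2$. Thus \eqref{eq:s} and \eqref{eq:ibp} give
\begin{equation}\label{eq:boot}
\E Z_{nT}=\E v_n^\theta-\E[(\theta_{nT}-\theta_0)\delta(H)]\le C(1+n)N_0e^{bN_0/p}\Bigl(\sum_{j\le n}e^{2\kappa jT}\Bigr)^{1/2}.
\end{equation}
For $t=s+nT$ with $0\le s<T$, we apply \eqref{eq:boot} starting from time $s$, and use that $Z$ is multiplicative and that $\E[Z_se^{aN_s}]\le Ce^{a'N_0}$.

If $\mu>0$ we may take $\kappa<\mu/2$. Then \eqref{eq:boot} shows that $(P_\mu)$ implies $(P_{\mu/2})$. After finitely many steps we obtain $(P_\gamma)$. From now on we take $\mu=\gamma$ and $\kappa=-\gamma/4$. Then \eqref{eq:boot} gives
\begin{equation}\label{eq:poly}
\E Z_t\le C(1+t)e^{aN_0}.
\end{equation}

\emph{Step 2: spreading of $r_t$.} Take $v_0=0$, and let $w$ be the unit vector in the $r$ direction. Since $F$ does not depend on $r$, we have $J_{s,t}w=w$. Therefore
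\[
v_n^r=n+D_Hr_{nT},
\]
and $s_j\le Ce^{bN_0/p}$ by \eqref{eq:s}. For $\ell\geq1$ choose a smooth $\Phi$ with $0\le\Phi'\le1$, $\Phi'=1$ on $[-\ell,\ell]$, and $|\Phi|\le2\ell$. By \eqref{eq:ibp},
\[
n\,\P(|r_{nT}|\le\ell)\le\E[\Phi'(r_{nT})v_n^r]-\E[\Phi(r_{nT})\delta(H)]\le C\ell\sqrt n\,e^{bN_0/p}.
\]
Take $\ell=\log n$. By \eqref{eq:poly} we also have $\P(r_{nT}<-\ell)\le Cn^{-1}e^{aN_0}$. After enlarging $a$, this gives $\P(r_{nT}\le\ell)\le Cn^{-1/3}e^{aN_0}$. By H\"older's inequality,
\[
\E e^{-r_{nT}/4}\le n^{-1/4}+(\E Z_{nT})^{1/8}\,\P(r_{nT}\le\ell)^{7/8}\le Cn^{-1/6}e^{aN_0}.
\]

\emph{Step 3: exponential decay.} The Cauchy--Schwarz inequality and Lemma~\ref{lem:lyap} now give
\[
\E\bigl[e^{-r_{nT}/8}e^{aN_{nT}}\bigr]\le Cn^{-1/12}e^{(1/2+e^{-cnT})aN_0}\le\tfrac12e^{aN_0}
\]
for some fixed $n$, uniformly in $\omega_0,x_0,\theta_0$. We iterate this with the Markov property and treat intermediate times as in Step 1. With $\lambda=8\log2/(nT)$ we obtain
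\begin{equation}\label{eq:chaos}
\E|DX_t(x)e|^{-1/8}\le Ce^{-\lambda t/8+a'N_0}.
\end{equation}
Estimates \eqref{eq:poly} and \eqref{eq:chaos} prove the theorem.\qed

\section{Loss of analyticity}

Fix an integer $m>\gamma/\lambda$. Put $\vartheta=2m/(2m+1)$ and
\[
y(\omega)=1+\sup_{x\in\T,\,|v|=1}|(v\cdot\nabla)^m\omega(x)|,
\]
which is comparable to $1+\|\omega\|_{C^m}$. We write $y_t=y(\omega_t)$. The constants $b,T,L$ are chosen afresh in this section.

The idea is that once $y$ is large, the $m$-th derivatives are transported almost passively, and by \eqref{eq:chaos} they keep growing. For a large constant $C$ let
\[
\Xi=Ce^{CT+C\int_0^TN}\Bigl(1+\sup_{t\le T}|W_t|+\int_0^T(N_t+|W_t|)^2dt\Bigr)^C .
\]
By Lemma~\ref{lem:lyap}, $\E\,\Xi^r\le C_{r,T}e^{L_rN_0}$ for every $r$, with $L_r$ independent of $T$.

\begin{lemma}\label{lem:jet}
Let $\omega_0\in C^m$. Then $y_t\le\Xi\,y_s$ for $0\le s\le t\le T$. Moreover, there are a point $x$ and unit vectors $v_1,\dots,v_m$, depending only on $\omega_0$, such that
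\[
y_T\ge\Gamma y_0-\Xi\,y_0^\vartheta,\qquad\Gamma=C_m^{-1}e^{-\gamma T}\prod_{i=1}^m|DX_T(x)v_i| .
\]
\end{lemma}

\begin{lemma}\label{lem:irr}
For every $\omega_0\in L^4$, $T>0$, and nonempty open set $\mathcal O\subset L^4$, we have $\P(\omega_T\in\mathcal O)>0$.
\end{lemma}

The proofs are in Sections~\ref{app:jet} and~\ref{app:irr}.

\begin{proof}[Proof of Theorem~\ref{thm:loss}]
Fix $0<\beta<m\lambda-\gamma$, and put $\eta=1/(16m)$ and $k=2\eta/(1-\vartheta)$. If $\Gamma y_0\ge2\Xi y_0^\vartheta$, then $y_T\ge\Gamma y_0/2$. Otherwise $y_T\geq1$ and $y_0^{2\eta}\le(2\Xi/\Gamma)^k$. Since $\Gamma^{-1}\le\Xi$, in both cases
\[
y_T^{-\eta}\le2\Gamma^{-\eta}y_0^{-\eta}+(2\Xi^2)^ky_0^{-2\eta}.
\]
By H\"older's inequality and \eqref{eq:chaos}, $\E\,\Gamma^{-2\eta}\le Ce^{-2\eta(m\lambda-\gamma)T+a'N_0}$. Let $V=y^{-\eta}e^{bN}$. The Cauchy--Schwarz inequality and Lemma~\ref{lem:lyap} give
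\[
\E V(\omega_T)\le\bigl(C_be^{-\eta(m\lambda-\gamma)T}+C_{b,T}\,y_0^{-\eta}\bigr)\,y_0^{-\eta}e^{(L+be^{-cT})N_0},
\]
with $L$ independent of $b$ and $T$. Choose $b=2L$, then $T$ large, then $Q$ large. We obtain
\begin{equation}\label{eq:drift}
\E V(\omega_T)\le e^{-\eta\beta T}V(\omega_0)\qquad\text{whenever }y_0>Q .
\end{equation}
Thus $e^{\eta\beta nT}V(\omega_{nT})$, stopped on entering $\mathcal C=\{y\le Q\}$, is a nonnegative supermartingale. On $\mathcal C$ we have $V\ge Q^{-\eta}$. Hence, from any state with $V\le\frac12Q^{-\eta}$, the chain $\omega_{nT}$ avoids $\mathcal C$ forever with probability at least $\frac12$.

Let $\mathcal O=\{\|\omega\|_{L^4}<1,\ y(\omega)>Q'\}$, where $y=\infty$ outside $W^{m,\infty}$. This set is nonempty, and it is open in $L^4$ because $y$ is lower semicontinuous. Splitting $q$ at frequency $y$ shows that $N\le C(1+\log y)^{1/3}$ on $\mathcal O\cap C^m$. So $V\le\frac12Q^{-\eta}$ there, if $Q'$ is large.

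The function $\omega_0\mapsto\P(\omega_T\in\mathcal O)$ is lower semicontinuous on $L^4$, and it is positive by Lemma~\ref{lem:irr}. Since $\mathcal C$ is precompact in $L^4$, it is at least some $p_0>0$ on $\mathcal C$. Each visit to $\mathcal C$ is therefore the last one with conditional probability at least $p_0/2$. Almost surely there are finitely many visits.

For each $j$, the supermartingale started at step $j$ is almost surely bounded. Applying this after the last visit gives $\inf_n e^{-\beta nT}y_{nT}>0$ almost surely.

For $nT\le t\le(n+1)T$, Lemma~\ref{lem:jet} gives $y_t\ge y_{(n+1)T}/\Xi_n$, where $\Xi_n$ is the variable $\Xi$ for this interval. Since $\sup_n\E\,\Xi_n<\infty$, the Borel--Cantelli lemma gives $\log\Xi_n=o(n)$. Letting $\beta\uparrow m\lambda-\gamma$ proves \eqref{eq:growth}.

Under the bound in (1), \eqref{eq:growth} yields $\limsup t^{-1}\log\tau(t)\le-\lambda+(\gamma+C)/m$. Letting $m\to\infty$ proves (1).

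For (2), invariant measures exist by the Krylov--Bogoliubov theorem, Lemma~\ref{lem:lyap}, and the compactness of $\{N\le R\}$. Suppose that one of them charged a ball of $C^m$. By Poincar\'e recurrence, with positive probability the stationary solution would start in that ball and return to it at arbitrarily large times. This contradicts \eqref{eq:growth}.
\end{proof}

\section{Application to determining modes}

\begin{proof}[Proof of Theorem~\ref{thm:modes}]
We have shown that $(P_\gamma)$ holds. Apply Proposition~\ref{prop:high} with $\kappa=-\gamma/4$, and let $M_*=2M$. The difference $\rho=\omega-\tilde\omega$ solves the first equation of \eqref{eq:lin} with $h=0$. Put
\[
s_n=\bigl(\E\,e^{bN_{nT}}\|\rho_{nT}\|_{-1,p}^p\bigr)^{1/p}.
\]
On $\{N_{nT}>R\}$ we use \eqref{eq:out}. On the complement we use \eqref{eq:in} for $\Pi_M\rho_{nT}$ and \eqref{eq:crudeJ} for $S_M\rho_{nT}$. The Markov property and Minkowski's inequality give
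\[
s_{n+1}\le e^{-\gamma T/4}s_n+C\bigl(\E\,\mathbf 1_{\{N_{nT}\le R\}}\|S_M\rho_{nT}\|_{-1,p}^p\bigr)^{1/p}.
\]
The last term tends to zero by the hypothesis and bounded convergence. Hence $s_n\to0$. By \eqref{eq:J} and Lemma~\ref{lem:lyap}, $\|\rho_t\|_{-1,p}\to0$ in probability as $t\to\infty$.

Finally, $\|\rho_t\|_{L^2}^2\le j^2\|\rho_t\|_{-1,2}^2+q(\rho_t)/\log j$ for every $j\geq2$, and $\sup_t\E\,q(\rho_t)<\infty$. So $\rho_t\to0$ in $L^2$ in probability. Since $K:L^2\to H^3$ is bounded, the theorem follows.
\end{proof}

\section{Appendix}

\subsection{Proof of Lemma~\ref{lem:lyap}}\label{app:lyap}
We take the data smooth. The kernel of $G$ has integral one and is bounded below by a positive constant. On mean-free functions we may subtract that constant, so $\gamma\|G\omega\|_{L^4}\le(\gamma-\gamma_1)\|\omega\|_{L^4}$ for some $\gamma_1>0$. It\^o's formula gives
\[
dn\le(-\gamma_1n+C)dt+dM_1,\qquad d\langle M_1\rangle\le C\,dt .
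\]

For $q$ we use a logarithmic commutator estimate (cf.~\cite{Le}). If $j+k=l$, then $\hat u_j\cdot k=\hat u_j\cdot l$. Hence
\[
|\hat u_j\cdot k|\,\bigl|\log|l|-\log|k|\bigr|\le|j||\hat u_j| .
\]
By antisymmetry of $u\cdot\nabla$,
\[
|\langle u\cdot\nabla\omega,\log(e\Lambda)\omega\rangle|\le C\|\omega\|_{L^2}^2\sum_j|j||\hat u_j|\le C\|\omega\|_{L^2}^3 .
\]
The symbol of $\gamma(I-G)$ is at least $\gamma_0=\nu/(1+\alpha^2)$. Therefore $dq\le(-2\gamma_0q+Cn^3)dt+dM_2$, with $d\langle M_2\rangle\le Cn^2dt$.

For $A$ large, $Y=q+An^3$ then satisfies $dY\le(-3cY+CY^{2/3})dt+dM_3$, with $d\langle M_3\rangle\le CY^{4/3}dt$. Since $Y\mapsto Y^{1/3}$ is concave,
\[
dN\le(-cN+C)dt+dM,\qquad d\langle M\rangle\le C\,dt .
\]
The same inequality holds for the average $N_t$ over two solutions.

Let $\phi(s)=(a/c)(1-e^{-c(t-s)})+be^{-c(t-s)}$, so that $\phi'=c\phi-a$ and $\phi(t)=b$. Integrating $d(\phi N)$ gives
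\[
bN_t+a\int_0^tN\le\phi(0)N_0+C\int_0^t\phi+\int_0^t\phi\,dM .
\]
Now $\E\exp\int_0^t\phi\,dM\le\exp(C\int_0^t\phi^2)$, and $\int_0^t(\phi+\phi^2)\le C(a+a^2)t+C(b+b^2)$. The lemma follows.\qed

\subsection{Proof of Lemma~\ref{lem:sym}}\label{app:sym}
Write $X=X_T$ and $D=1+\|DX\|_{C^1}$. Choose smooth functions $\chi_j$ supported in balls $B(x_j,\delta)$, with $\sum\chi_j^2=1$, and put $A_j=DX(x_j)$. Let $m_j$ be the vector-valued Fourier multiplier with symbol
\[
m_j(k)=-i\,\frac{A_j^{-1}A_j^{-T}k}{|A_j^{-T}k|^2},\qquad m_j(0)=0 .
\]
Then $\ddiv m_jf$ equals $f$ minus its mean. Since $\det A_j=1$, we also have $|A_jm_j(k)|=|A_jk^\perp|^{-1}$ and $|m_j(k)|\le D^2/|k|$.

Set $w=\sum_j\chi_j\,m_j(\chi_j\rho)$. Then $\ddiv w=\rho+\mathcal R$. The remainder $\mathcal R$ consists of the terms $\nabla\chi_j\cdot m_j(\chi_j\rho)$ and of the means of the $\chi_j\rho$ multiplied by $-\chi_j$. Thus $\|\mathcal R\|_{-1,2}\le C_\delta D^2\|\rho\|_{-2,2}$.

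As $X$ preserves area, $U_T\ddiv w=\ddiv\bigl((DX\,w)\circ X^{-1}\bigr)$. On the support of $\chi_j$ we have $|DX\,A_j^{-1}|\le1+CD^2\delta$. The Cauchy--Schwarz inequality in $j$ and Parseval's identity give
\[
\|U_T\rho\|_{-1,2}^2\le2(1+CD^2\delta)^2\sum_j\sum_{k\ne0}\frac{|\widehat{\chi_j\rho}_k|^2}{|A_jk^\perp|^2}+C_\delta D^6\|\rho\|_{-2,2}^2 .
\]
Here $|k|^2|A_jk^\perp|^{-2}\le D^2$ is a value of $Z_T$, and the coefficients $\widehat{\chi_j\rho}_k$ are deterministic.

Write $\rho=\ddiv w_0$ with $w_0=\nabla\Delta^{-1}\rho$. Then $\chi_j\rho=\ddiv(\chi_jw_0)-\nabla\chi_j\cdot w_0$, so that
\[
\sum_j\sum_{k\ne0}|k|^{-2}|\widehat{\chi_j\rho}_k|^2\le2\|\rho\|_{-1,2}^2+C_\delta\|\rho\|_{-2,2}^2 .
\]
Taking expectations, the coefficient of $\|\rho\|_{-1,2}^2$ is at most $8\sup\E Z_T+C\delta^2\E D^6$. By \eqref{eq:U} and Lemma~\ref{lem:lyap}, $\E D^6$ is bounded in terms of $T$ and $R$. It remains to take $\delta$ small.\qed

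\subsection{Proof of Lemma~\ref{lem:dense}}\label{app:dense}
We work on the almost sure event on which the dyadic quadratic covariations of the $W^k$ converge to $\delta_{kl}t$ uniformly on $[0,T]$. On this event, for all $C^1$ functions $\phi,\phi_k$,
\begin{equation}\label{eq:qv}
\phi+\sum_k\phi_kW^k\equiv0\quad\Longrightarrow\quad\phi_k\equiv0\text{ for all }k .
\end{equation}
Indeed, the quadratic variation of the sum is $\int\sum\phi_k^2\,dt$.

Let $\ell\in\X^*$ annihilate the range of $\mathcal A_T$, and put $\Phi_t(v)=\ell(J_{t,T}v)$. Let $\mathcal V$ be the space of mean-free trigonometric polynomials $e$ with $\Phi_t(e,0)=0$ for all $t$. Then $e_k\in\mathcal V$ for $k\in\ZZ$.

Write the homogeneous system \eqref{eq:lin} as $\dot v=L_tv$. Call a path $f=(f^1,f^2)\in C([0,T];\X)$ \emph{regular} if $f^2$ is $C^1$ and $(\partial_t+u\cdot\nabla)f^1\in C([0,T];W^{-1,p})$. For such a path, Duhamel's formula shows that $\Phi_t(f_t)$ is $C^1$, with derivative $\Phi_t(\partial_tf-L_tf)$. Constant paths $(e,0)$ with $e$ smooth are regular. Hence for $e\in\mathcal V$,
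\begin{equation}\label{eq:Le}
0=\Phi_t\bigl(L_t(e,0)\bigr)=\Phi_t(f_t)-\sum_kb_kW^k_t\,\Phi_t\bigl(B(e,e_k)+B(e_k,e),0\bigr),
\end{equation}
where
\[
f_t=\bigl(-K\bar\omega\cdot\nabla e-Ke\cdot\nabla\bar\omega-\gamma(I-G)e,\ F[Ke](z_t)\bigr).
\]

We check that $f$ is regular. The path $z_t$ is $C^1$, and $K\bar\omega\in C^1([0,T];W^{2,p})$ by \eqref{eq:bar}. The only remaining term is $w\cdot\nabla\bar\omega$, with $w=Ke$. For it we have
\[
(\partial_t+u\cdot\nabla)(w\cdot\nabla\bar\omega)=(u\cdot\nabla w-w\cdot\nabla u)\cdot\nabla\bar\omega+w\cdot\nabla(\partial_t+u\cdot\nabla)\bar\omega .
\]
The vector fields on the right are continuous and divergence-free. Both $\bar\omega$ and $(\partial_t+u\cdot\nabla)\bar\omega$ lie in $C([0,T];L^p)$, by \eqref{eq:bar}. So the right side lies in $C([0,T];W^{-1,p})$.

By \eqref{eq:qv} and \eqref{eq:Le}, $B(e,e_k)+B(e_k,e)\in\mathcal V$. By (S) and density, $\Phi_t(\rho,0)=0$ for all $\rho$. The first equality in \eqref{eq:Le} at $t=T$ then gives $\ell(0,F[Ke](z_T))=0$ for every mean-free trigonometric polynomial $e$. These vectors span $\R^4$, because the value and the trace-free gradient of $Ke$ at a point can be prescribed freely. Hence $\ell=0$.\qed

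\subsection{Proof of Lemma~\ref{lem:jet}}\label{app:jet}
For a homogeneous polynomial $P$ on $\R^2$ put $|P|=\sup_{|v|=1}|P(v)|$. Fix $x$, and let
\[
P_t(v)=\bigl((v\cdot\nabla)^m\bar\omega_t\bigr)(X_t(x)),\qquad A_t=DX_t(x).
\]
We differentiate \eqref{eq:bar} $m$ times. The terms containing $\nabla u$ and $D^m\bar\omega$ cancel against $\dot A_t=\nabla u\,A_t$, and we obtain
\begin{equation}\label{eq:jet}
\frac d{dt}\bigl(e^{\gamma t}P_t\circ A_t\bigr)=e^{\gamma t}R_t\circ A_t .
\end{equation}
Here $R_t$ collects the products $D^ju\,D^{m+1-j}\bar\omega$ with $2\le j\le m$, and the $m$-th derivatives of the right side of \eqref{eq:bar}.

By the Gagliardo--Nirenberg inequality, for $0\le i\le m$,
\[
\|D^i\bar\omega\|_{L^\infty}\le C\|\bar\omega\|_{L^4}^{1-\vartheta_i}y(\bar\omega)^{\vartheta_i},\qquad\vartheta_i=\frac{2i+1}{2m+1}.
\]
Moreover, $\|D^ju\|_{L^\infty}\le C\|D^{j-2}\omega\|_{L^4}$ and $\|D^mG\omega\|_{L^\infty}\le C\|D^{m-1}\omega\|_{L^\infty}$. Since $\vartheta_{j-2}+\vartheta_{m+1-j}=\vartheta$, we get
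\[
|R_t|\le C(N_t+|W_t|)^2\,y(\bar\omega_t)^\vartheta .
\]

Integrate \eqref{eq:jet} from time $s$, use \eqref{eq:U}, and take the supremum over $x$ and $t$. Young's inequality absorbs the sublinear term and gives $y_t\le\Xi y_s$. Inserting this bound back into \eqref{eq:jet} gives
\[
y_T\ge e^{-\gamma T}|P_0\circ A_T^{-1}|-\tfrac12\Xi\,y_0^\vartheta ,
\]
after enlarging the constant in $\Xi$.

Choose $x$ with $|P_0|=y_0-1$; if this number is zero the claim is trivial. Factor $P_0=\prod\ell_i$ into complex linear forms. By compactness, the norm of a product of $m$ linear forms is comparable to the product of their norms. Either the real or the imaginary part of $\ell_i$ is a covector $\xi_i$ with $|\xi_i|\ge|\ell_i|/2$. With $v_i=\xi_i^\perp/|\xi_i|$,
\[
|\ell_i\circ A_T^{-1}|\ge|A_T^{-T}\xi_i|=|A_T\xi_i^\perp|\ge\tfrac12|\ell_i|\,|A_Tv_i| .
\]
Hence $e^{-\gamma T}|P_0\circ A_T^{-1}|\ge\Gamma(y_0-1)$. Since $\Gamma\le\Xi/2$, the lemma follows.\qed

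\subsection{Proof of Lemma~\ref{lem:irr}}\label{app:irr}
We use the saturation method of Agrachev and Sarychev \cite{AS}, in the scaling form of \cite{GHM}. Related results for second-grade fluids are in \cite{NR}.

Let $\mathcal S$ be the set of trigonometric polynomials $e$ with the following property: from each $\omega\in L^4$, any $L^4$-neighborhood of $\omega+e$ can be reached in arbitrarily short time, using a suitable continuous path $W$. By continuous dependence on the data, $\mathcal S$ is closed under addition. Fast linear paths $W$ and \eqref{eq:bar} show that $\mathcal S$ contains the range of $\sigma$.

Suppose that $\R e\subset\mathcal S$. Start from $\omega+Ae$, with $A$ large and $W=0$, and write the solution at time $s/A^2$ as $Ae+w(s)$. Then
\begin{multline*}
\partial_sw+(A^{-1}Ke+A^{-2}Kw)\cdot\nabla w=-B(e,e)\\-A^{-1}\bigl(B(w,e)+\gamma(I-G)e\bigr)+A^{-2}\bigl(g-\gamma(I-G)w\bigr).
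\end{multline*}
As $A\to\infty$, $w$ stays bounded in $L^4$ on $[0,1]$, and the advecting field tends to zero uniformly. Integrating along characteristics gives $w(1)\to\omega-B(e,e)$ in $L^4$. We may add $Ae$ beforehand and subtract it afterwards, up to arbitrarily small errors. Hence $-B(e,e)\in\mathcal S$.

For real Fourier modes $e,e'$ and $\xi\in\R$ we have $B(e+\xi e',e+\xi e')=\xi(B(e,e')+B(e',e))$. So the largest linear subspace of $\mathcal S$ satisfies the hypotheses of (S), and it contains all mean-free trigonometric polynomials.

Now choose a small ball in $\mathcal O$ and $\epsilon\in(0,T)$ such that solutions with $W=0$ starting in this ball stay in $\mathcal O$ for time $\epsilon$. Keep $W=0$ until time $T-\epsilon$, steer into the ball in time less than $\epsilon$, and then keep $W$ constant. This path gives $\omega_T\in\mathcal O$. By continuity, so do all paths in a uniform neighborhood of it, and such a neighborhood has positive Wiener measure.\qed

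\end{document}
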